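\documentclass[]{amsart}
\usepackage[]{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\trop}{\operatorname{trop}}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\begin{document}
\title{Torsion in the dual complex of a hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite complexes are homotopy retracts of dual complexes of isolated hypersurface singularities. All of them also occur in Berkovich spaces of smooth projective hypersurfaces, in every residue characteristic, so these spaces obey no integral Lefschetz theorem. The same construction gives smooth hypersurfaces over local fields with many zero-cycles that cohomology does not detect.
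\end{abstract}

Given an integer $n\ge 2$, call a finite complex $C$ {\em $n$-admissible} if the following conditions hold:
\begin{enumerate}
\item[(A1)] $C$ is simply connected.
\item[(A2)] $H^i(C,\Q)=0$ for $0<i<n$.
\item[(A3)] $H^i(C,\Z)=0$ for $i>n$.
\end{enumerate}
Bouquets of $n$-spheres are examples, and so are simply connected $\Q$-acyclic complexes of dimension at most $n$. We say that $C$ is a {\em homotopy retract} of a space $L$ if there are maps $C\to L\to C$ whose composite is homotopic to the identity. The three conditions pass to homotopy retracts.

The dual complex of a log resolution of an isolated complex hypersurface singularity of dimension $n+1$ is $n$-admissible. Condition (A1) is a theorem of Stepanov \cite{step}. Condition (A2) follows from the bound of Arapura, Bakhtary and W{\l}odarczyk \cite{abw} on weight zero cohomology by coherent cohomology, and (A3) holds for dimension reasons. Since the link is $(n-1)$-connected \cite{milnor}, one might expect the dual complex to be a bouquet of spheres. Payne \cite{payne1} proved this for Newton nondegenerate hypersurfaces. He asked which homotopy types arise from rational singularities, isolated Cohen--Macaulay singularities and affine varieties, and which hypotheses force a bouquet. Koll\'ar \cite{kollar} answered the question for rational singularities, by a construction that does not control the embedding dimension. The global counterpart is the Lefschetz theorem for Berkovich spaces. With integer coefficients it can fail \cite[\S 5]{payne2}, although it holds for theta divisors of Jacobians \cite{shen}. We know of no earlier counterexample in which the ambient variety is projective space.

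We show that for homotopy retracts there are no restrictions beyond (A1)--(A3). Every $n$-admissible complex is a homotopy retract of the Berkovich space of a smooth hypersurface in $\PP^{n+1}$, and of the dual complex of an isolated hypersurface singularity in $\C^{n+2}$. In particular, arbitrary torsion occurs in every degree where it is not already excluded. The reason is that a rational class on a dual complex survives in the cohomology of the variety, whereas a class with finite coefficients can be killed by finite monodromy. The method also shows that any finite abelian group is a quotient of the Chow group of degree zero $0$-cycles on a smooth $p$-adic hypersurface of any given dimension. We determine the homotopy retracts only, and not the exact homotopy types: the construction leaves a complementary summand that we do not control.

\section{Branched covers of complexes}

This section is purely topological. Polyhedra are compact, groups are finite and actions are piecewise linear. We triangulate a $G$-polyhedron $Y$ so that $G$ acts simplicially, and so that an element preserving a simplex fixes it pointwise. Write $Y_G=(Y\times EG)/G$.

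A {\em cover} of $(Y,G)$ is a pair $(Y',G')$, with a surjection $G'\to G$ and an equivariant piecewise linear map $Y'\to Y$ that identifies $Y$ with the quotient of $Y'$ by $\ker(G'\to G)$. Covers can be composed. They change neither $\dim Y$ nor $Y/G$, and they induce maps $Y'_{G'}\to Y_G$. The next two lemmas are topological analogues of results on killing cohomology by finite covers, such as \cite{bhatt}.

\begin{lemma}\label{lemma:sym}
Let $A$ be a finite abelian group. Then $(Y,G)$ has a cover such that $H^q(Y,A)\to H^q(Y',A)$ is zero for all $q>0$.
\end{lemma}

\begin{proof}
There are finitely many classes, so it is enough to kill one class $\alpha\in H^q(Y,\Z/m)$. Let $M_1=S^1\cup_m e^2$, with universal cover $\tilde M_1$. Let $M$ and $\tilde M$ be the $(q-1)$-fold suspensions of these spaces. Then $\tilde M$ is $q$-connected and $M=\tilde M/(\Z/m)$.

By the Dold--Thom theorem \cite{dt}, the infinite symmetric product of $M$ is a $K(\Z/m,q)$. So for some $a$, the class $\alpha$ is pulled back along a piecewise linear map
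$$Y\to \mathrm{Sym}^aM=\tilde M^a/N,\qquad N=(\Z/m)\wr S_a .$$
Let $\pi:Y_1\to Y$ be the pullback of $\tilde M^a\to \mathrm{Sym}^aM$. Then $Y_1/N=Y$, and $\pi^*\alpha=0$ because $H^q(\tilde M^a,\Z/m)=0$. To restore the symmetry, put
$$Y'=\{(y,(y_g)_{g\in G})\in Y\times \textstyle\prod_{g\in G}Y_1 \mid \pi(y_g)=g^{-1}y\},\qquad G'=N\wr G .$$
This is a cover of $(Y,G)$, and $Y'\to Y$ factors through $\pi$.
\end{proof}

\begin{lemma}\label{lemma:borel}
If $A$ is finite and $j\ge 2$, every class $\alpha\in H^j(Y_G,A)$ vanishes on some cover.
\end{lemma}

\begin{proof}
The spectral sequence $H^p(G,H^q(Y,A))\Rightarrow H^{p+q}(Y_G,A)$ is natural for covers. If $\alpha$ has filtration at least $p$, where $p<j$, then on the cover given by lemma~\ref{lemma:sym} it has filtration at least $p+1$. We may therefore assume that $\alpha$ comes from $H^j(G,H^0(Y,A))$.

Write $G$ as a quotient of a free profinite group. This has cohomological dimension at most one, and its cohomology is the direct limit of that of its finite quotients \cite[Ch.~I]{serre1}. Hence the class dies on some finite $G'$ surjecting onto $G$, and we take the cover $(Y,G')$.
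\end{proof}

\begin{prop}\label{prop:top}
Let $r:C\to P$ be a map from a polyhedron to a simply connected complex whose homotopy groups are finite and almost all zero. There is a group $G\ne 1$ and a $G$-polyhedron $Y$ with $Y/G=C$, having the following property. For every compact Hausdorff space $\tilde B$ with a free $G$-action, and every equivariant map $\tilde B\to Y$, the composite $\tilde B/G\to C\to P$ is null homotopic.
\end{prop}

\begin{proof}
Start with $Y=C$ and the trivial action of $\Z/2$. Let $P_j$ be the Postnikov sections of $P$, so that $P_1$ is a point. If $Y_G\to P_{j-1}$ is null homotopic, then $Y_G\to P_j$ factors up to homotopy through the fibre $K(\pi_j(P),j)$. By lemma~\ref{lemma:borel} it becomes null homotopic on a cover. After finitely many steps $Y_G\to P$ is null homotopic.

Finally, $\tilde B\to\tilde B/G$ is a principal $G$-bundle, so there is an equivariant map $\tilde B\to EG$. Thus $\tilde B/G\to C$ factors through $Y_G$.
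\end{proof}

\begin{ex}
Let $C$ be the suspension of $\R\PP^2$, and let $r:C\to K(\Z/2,2)$ be the nonzero class. We can take $Y=S^3$ with the suspension of the antipodal involution. Indeed $H^2(Y_G,\Z/2)=H^2(G,\Z/2)$ is detected at a fixed point, where every class coming from $C$ vanishes.
\end{ex}

\section{Skeleta and torsors}

Our reference for non-archimedean geometry is \cite{berk1}. Let $K$ be a field which is complete for a nontrivial non-archimedean absolute value, with valuation ring $K^\circ$ and residue field $k$. Fix $t\in K$ with $0<|t|<1$. The completed residue field of a point $\xi$ of a Berkovich space is denoted by $\HH(\xi)$. If $\xi$ lies in an affine space, $\|\xi\|$ is the largest absolute value of its coordinates. The unit polydisc $\B=\{\|\xi\|\le 1\}$ is compact.

We will work with schemes
$$Z=\{f_1=\dots=f_c=0\}\subset \A^n\times\A^c,$$
with coordinates $(y,z)$. Call a point of $Z$ {\em regular} if $J=\det(\partial f_i/\partial z_j)$ does not vanish there, that is, if $Z\to\A^n$ is \'etale there. Call $Z$ {\em triangular} if each $f_i$ involves only $y,z_1,\dots,z_i$.

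We use Hensel's lemma in the following form. Let $\mathcal A$ be a reduced affinoid algebra with the supremum norm, and let $f_1,\dots,f_c\in\mathcal A[z]$ and $a\in\mathcal A^c$ have coefficients and entries of norm at most $1$. If $|J(a)|\ge\gamma$ everywhere and $\|f(a)\|\le\eta<\gamma^2$, then $f$ has a zero $a'\in\mathcal A^c$ with $\|a'-a\|\le\eta/\gamma$, and $|J(a')|=|J(a)|$. Over a valued field, two integral zeros at which $|J|\ge\gamma$ are equal if their distance is less than $\gamma$.

The first task is to put a given $G$-polyhedron inside a variety. We do this with a variant of the Godeaux--Serre construction \cite{serre2}.

\begin{prop}\label{prop:skel}
Suppose that $k$ is algebraically closed, and let $Y$ be a $G$-polyhedron of dimension at most $n$. Then there exist
\begin{enumerate}
\item[(a)] a triangular scheme $V$ over $\A^n$, all of whose points are regular, and a $G$-torsor $\tilde V=\mathrm{Spec}\,\OO(V)[u]/(p)$ over $V$, where $p$ is monic with invertible discriminant;
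\item[(b)] functions $g_1,\dots,g_l\in\OO(V)$ such that $W=\{\max |g_j|\le 1\}\subset V^\an$ is compact;
\item[(c)] an equivariant map $\tilde W\to Y$, where $\tilde W\subset\tilde V^\an$ is the preimage of $W$;
\item[(d)] a section $\sigma_0:Y/G\to W$ of the induced map $W\to Y/G$, on whose image $\max|g_j|\le |t|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $S$ be the disjoint union of the vertex set of $Y$ and $n+2$ copies of $G$. Then $Y$ is a subcomplex of the standard simplex $\Delta^S\subset\R^S$. The group $G$ permutes the coordinates $x_s$ of $\A^S_k$, and it acts freely outside a closed set of codimension at least $n+2$.

Embed $\A^S_k/G$ in an affine space, and let $T\subset\A_k^S$ be the preimage of a general affine subspace of codimension $|S|-n-1$. Then $T$ lies in the free locus, on which the map to the affine space is unramified. Apply Bertini's theorem \cite[\S 6]{jou} to each coordinate subspace. For $\tau\subseteq S$, the scheme
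$$T_\tau=T\cap\{x_s=0 \text{ for } s\in\tau\}$$
is smooth of dimension $n+1-|\tau|$. It is irreducible if $|\tau|\le n$, finite and nonempty if $|\tau|=n+1$, and empty otherwise.

The equations of $T$ are linear combinations of orbit sums of monomials, so they lift to invariant polynomials over $K^\circ$. These lifts, together with $\prod_s x_s=t$, define a $G$-scheme $\mathcal V$ over $K^\circ$. It is strictly semistable along its special fibre, and its strata are the components of the $T_\tau$ with $\tau\neq\emptyset$.

By \cite[\S\S 4--5]{berk2}, the dual complex of the special fibre embeds equivariantly in $\mathcal V_K^\an$ as the skeleton $\tilde\Delta$. A point of an open cell reduces to the generic point of the corresponding stratum. The equivariant map
$$\trop:\mathcal V_K^\an\to\R^S,\qquad \xi\mapsto(\log|x_s(\xi)|/\log|t|)_{s\in S}$$
sends each cell homeomorphically onto the corresponding face of $\Delta^S$. So $\tilde\Delta$ consists of the $(n-1)$-skeleton of $\Delta^S$, with at least one cell over each $n$-dimensional face.

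Choose one simplex from each orbit of $n$-simplices of $Y$, and one cell of $\tilde\Delta$ over it. Let $\tilde Y\subseteq\tilde\Delta$ be the union of the $G$-orbits of these cells and the $(n-1)$-skeleton of $Y$. Since stabilizers fix simplices of $Y$ pointwise, $\trop$ induces a continuous bijection $\tilde Y/G\to Y/G$. Its inverse will be $\sigma_0$.

Next we cut out $Y$ by inequalities. For each nonempty $\tau\subseteq S$ which is not a simplex of $Y$, let $b_\tau=\sum_{s\in\tau}\lambda_sx_s$, where the $\lambda_s\in K^\circ$ have general reductions. A stratum belonging to a cell of $\tilde Y$ does not lie in $T_\tau$, so $|b_\tau|=1$ on $\tilde Y$. Hence the invariant function
$$b=\prod_{\tau}\prod_{g\in G}g^*b_\tau$$
has absolute value $1$ on $\tilde Y$. Conversely, suppose that $|x_s(\xi)|\le 1$ for all $s$ and that $|b(\xi)|\ge1$. Then $\max_{s\in\tau}|x_s(\xi)|=1$ for every such $\tau$, which means that $\trop(\xi)\in Y$.

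The skeleton is connected and consists of Abhyankar points of the smooth locus. So it lies over the generic point of a single irreducible component $V^*$ of $\mathcal V_K$. This component is $G$-stable and generically smooth of dimension $n$, and $G$ acts faithfully on it. Let $E$ be its function field. Choose a separating transcendence basis $y$ of $E^G$ over $K$, and a primitive element $z_1$ of $E^G/K(y)$ with irreducible relation $f_1(y,z_1)=0$. Let $p$ be the minimal polynomial of a primitive element of $E/E^G$. For a suitable polynomial $\delta(y,z_1)$, the scheme
$$V=\{f_1=0,\ z_2\delta=1\}$$
is a dense open subset of $V^*/G$ on which $b$ is invertible, and (a) holds with $\tilde V$ its preimage in $V^*$. Note that $\tilde Y\subset\tilde V^\an$.

Let $h_1,\dots,h_l\in\OO(V)$ be the following functions: the elementary symmetric functions of the $x_s$, the function $1/b$, and the coordinates $y_i,z_i$ multiplied by a high power of $t$. All of them are bounded by $1$ on $\tilde Y$. The sets
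$$\tilde W_\epsilon=\{\max|h_j|\le 1+\epsilon\}\subset\tilde V^\an$$
are compact, and we have seen that $\trop(\tilde W_0)\subseteq Y$. Let $U$ be an invariant open neighbourhood of $Y$ in $\R^S$ which retracts equivariantly onto $Y$. By compactness, $\trop(\tilde W_\epsilon)\subset U$ for some $\epsilon>0$. Now take $g_j=th_j^m$ with $m$ so large that $|t|^{-1/m}\le1+\epsilon$. The map in (c) is $\trop$ followed by the retraction.
\end{proof}

The second task is to split the torsor along the boundary of $W$, without disturbing the inside.

\begin{lemma}\label{lemma:split}
Let $V$ be triangular with all points regular, and let $p\in\OO(V)[u]$ be monic of degree $d\ge2$ with invertible discriminant. Let $g_1,\dots,g_l\in\OO(V)$ be such that $W=\{\max|g_j|\le1\}$ is compact. Then there is a triangular scheme $Z$ and a finite morphism $\pi:Z\to V$ such that
\begin{enumerate}
\item[(a)] $p$ has a root in $\HH(\xi)$ for every $\xi$ in $B=\{\xi\in Z^\an\mid \max|g_j(\xi)|=1\}$;
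\item[(b)] over $W'=\{\max|g_j|\le|t|\}$, the map $\pi$ has an analytic section whose image consists of regular points.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=u^d+c_1u^{d-1}+\dots+c_d$. Define $Z$ by adjoining variables $w_1,\dots,w_l$ and equations
\begin{equation}\label{eq:interp}
w_j^d+c_1g_j^{N}w_j^{d-1}+\dots+c_dg_j^{dN}-t^{(d-1)M}w_j=0,
\end{equation}
where the positive integers $M$ and $N$ will be chosen in this order.

Suppose that $\xi\in B$ and $|g_j(\xi)|=1$. Then $u=w_j/g_j^N\in\HH(\xi)$ satisfies
$$p(u)=t^{(d-1)M}g_j^{-(d-1)N}u .$$
The $c_i$ are bounded on $W$, so $|u|\le\Lambda$ for a constant $\Lambda$ independent of $\xi$, $M$ and $N$. The discriminant is bounded below on $W$, so the roots of $p$ at any point of $W$ have mutual distance at least some fixed $\kappa>0$. Choose $M$ with $\Lambda|t|^{(d-1)M}<\kappa^d$. Then $|p(u)|<\kappa^d$, so some root of $p$ has distance less than $\kappa$ from $u$. By Krasner's lemma this root lies in $\HH(\xi)$. This proves (a).

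For (b), substitute $w_j=t^Ms$ in \eqref{eq:interp} and divide by $t^{dM}$. The result is
$$s^d-s+\sum_{i=1}^d c_i\,(g_j^N/t^M)^i s^{d-i}=0 .$$
For large $N$, the coefficients in the sum have norm less than $1$ on the affinoid $W'$. Hensel's lemma at $s=0$ gives a root in $\OO(W')$ at which the derivative is a unit.
\end{proof}

\section{Deformation to a hypersurface}

Fix a map $r:C\to P$ from a polyhedron to a simplicial complex, and a separable polynomial $q\in K[u]$. For a $K$-scheme $Z$ of finite type, let $Z^q\subseteq Z^\an$ be the set of points $\xi$ such that $q$ has no root in $\HH(\xi)$. This set is closed by Krasner's lemma. Except in theorem~\ref{thm:cycles} we will take $q=1$, so that $Z^q=Z^\an$.

Call $Z\subset\A^n\times\A^c$ {\em adapted} if there are continuous maps
$$\sigma:C\to Z^q,\qquad \rho:Z^q\to P$$
such that $\sigma$ is injective and its image consists of regular points, $\rho$ is constant outside a compact set, and $\rho\sigma$ is homotopic to $r$.

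A map from a compact space to $P$ lands in a finite subcomplex, and finite complexes are neighbourhood extensors for compact Hausdorff spaces. So maps from closed subsets extend to neighbourhoods, and homotopies extend as well. We use this freely.

\begin{prop}\label{prop:exist}
Suppose that $k$ is algebraically closed, $q=1$, $\dim C\le n$, and $P$ is as in proposition~\ref{prop:top}. Then there is an adapted triangular scheme.
\end{prop}

\begin{proof}
Take $Y$ and $G$ from proposition~\ref{prop:top}, apply proposition~\ref{prop:skel}, and then apply lemma~\ref{lemma:split}. Let $\sigma$ be $\sigma_0$ followed by the section of $\pi$. On the compact set $Z_W=\pi^{-1}(W)$ we have the map
$$\rho_0:Z_W\to W\to Y/G=C\to P,$$
and $\rho_0\sigma=r$.

Let $\tilde B$ be the preimage of $B$ in $(\tilde V\times_VZ)^\an$. The torsor is trivial over $\HH(\xi)$ for every $\xi\in B$, so $G$ acts freely on $\tilde B$, with quotient $B$. Moreover $\tilde B$ is compact and maps equivariantly to $\tilde W$, hence to $Y$. By proposition~\ref{prop:top}, the restriction of $\rho_0$ to $B$ is null homotopic. So $\rho_0$ is homotopic to a map $\rho$ which is constant on $B$. The frontier of $Z_W$ in $Z^\an$ lies in $B$, so $\rho$ extends by this constant to all of $Z^\an$.
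\end{proof}

\begin{lemma}\label{lemma:perturb}
Let $Z=\{f=0\}$ be adapted. After rescaling the coordinates, there is an $\eta>0$ with the following property. If $f'_1,\dots,f'_c$ are polynomials of any degree with $|f_i'-f_i|\le\eta$ on $\B$, then $Z'=\{f'=0\}$ is adapted, by maps $\sigma'$ and $\rho'$ such that $\|\xi\|<1$ on the image of $\sigma'$, and $\rho'$ is constant on $\{\|\xi\|\ge1\}$. If $\sigma$ takes values in $K$-points, then so does $\sigma'$.
\end{lemma}

\begin{proof}
Rescale so that $\|\xi\|<1$ on $\sigma(C)$, and so that $\rho$ has a constant value $*$ on $Z^q\cap\{\|\xi\|\ge1\}$. We may assume that the $f_i$ have coefficients in $K^\circ$.

Let $\B^q=\B\cap(\A^{n+c})^q$. Extend $\rho$ by $*$ to the closed subset
$$(Z^q\cap\B)\cup(\B^q\cap\{\|\xi\|=1\})$$
of $\B^q$, and then to a neighbourhood of this subset. By compactness, the neighbourhood contains
$$Q=\{\xi\in\B^q\mid \max|f_i(\xi)|\le\eta_0\}$$
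for some $\eta_0>0$. If $\eta\le\eta_0$, then $Z'^q\cap\B\subseteq Q$. Define $\rho'$ to be $\rho$ on this set and $*$ on $\{\|\xi\|\ge1\}$.

Choose $\gamma\in|K^*|$ with $|J|\ge\gamma$ on $\sigma(C)$, and let $Z_0$ be the affinoid $\{\xi\in Z^\an\cap\B\mid |J(\xi)|\ge\gamma\}$. It is \'etale over $\A^n$, hence reduced. Suppose that $\eta<\gamma^2$. Hensel's lemma gives $z'\in\OO(Z_0)^c$ with $f'(y,z')=0$ and $\|z'-z\|\le\eta/\gamma$. This defines a morphism $\phi:Z_0\to Z'^\an$ whose image consists of regular points, and which preserves the condition $\|\xi\|<1$.

The map $\phi$ is injective. Indeed, two points with the same image come from solutions $(y,z^{(1)})$ and $(y,z^{(2)})$ of $f=0$ in a common valued field, with $\|z^{(1)}-z^{(2)}\|\le\eta/\gamma<\gamma$, and such solutions are equal. Also $\HH(\phi(\xi))\subseteq\HH(\xi)$. So $\sigma'=\phi\sigma$ takes values in $Z'^q$, and in $K$-points if $\sigma$ does.

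For every polynomial $h$ with coefficients in $K^\circ$, we have
$$\big|\,|h(\phi(\xi))|-|h(\xi)|\,\big|\le\eta/\gamma\qquad(\xi\in Z_0).$$
The functions $|h|$ define the topology of the compact space $Q$. Hence $\rho'\sigma'$ converges uniformly to $\rho\sigma$ as $\eta\to0$, and the two maps are homotopic once $\eta$ is small.
\end{proof}

The next step is modelled on Mori's deformation of a cyclic cover to a hypersurface \cite{mori}.

\begin{prop}\label{prop:hyp}
Suppose that an adapted triangular scheme exists. Then there is a polynomial $F\in K[x_1,\dots,x_{n+1}]$ and an $\eta>0$ such that, whenever $|F'-F|\le\eta$ on $\B$, the hypersurface $\{F'=0\}$ is adapted with $\rho$ constant on $\{\|\xi\|\ge1\}$. If the original map $\sigma$ takes values in $K$-points, then so does the new one.
\end{prop}

\begin{proof}
By lemma~\ref{lemma:perturb}, the equations
$$f_1=t^Mz_2,\quad\dots,\quad f_{c-1}=t^Mz_c,\quad f_c=0$$
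define an adapted scheme for large $M$. Since $f_i$ involves only $y,z_1,\dots,z_i$, we can eliminate $z_2,\dots,z_c$ in turn. So this scheme is isomorphic over $\A^n$ to a hypersurface in $\A^n\times\A^1$, which is again adapted. Apply lemma~\ref{lemma:perturb} once more.
\end{proof}

The discriminant is a nonzero polynomial in the coefficients. So in each degree at least $\deg F$, we can choose $F'$ whose projective closure $X\subset\PP^{n+1}_K$ is smooth. The map $\rho$ extends by a constant to $X^q$.

\section{Retracts and zero-cycles}

Let $C$ be $n$-admissible. By (A1) and (A3), we can replace it by a homotopy equivalent polyhedron of dimension at most $n$. Let $r:C\to P$ be its $(n-1)$st Postnikov section. The homotopy groups of $P$ are finite by (A2) and Serre's theorem, so propositions~\ref{prop:exist} and~\ref{prop:hyp} apply. It remains to lift $\rho$ from $P$ to $C$.

\begin{lemma}\label{lemma:lift}
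Let $L$ be a compact Hausdorff space of covering dimension at most $n$, with the homotopy type of a finite complex. Suppose that $\sigma:C\to L$ is injective and that $\rho:L\to P$ satisfies $\rho\sigma\simeq r$. Then $C$ is a homotopy retract of $L$.
\end{lemma}

\begin{proof}
Up to homotopy, $\sigma$ is an inclusion $C\subseteq\Delta$ of finite complexes, and $\rho$ is an extension of $r$ to $\Delta$. The homotopy fibre of $r$ is $(n-1)$-connected. So the obstructions to a lift $\Delta\to C$ of $\rho$ that extends the identity lie in
$$H^{j+1}(\Delta,C;\pi_j(C)),\qquad j\ge n .$$
These groups are isomorphic to the \v{C}ech cohomology groups of the pair $(L,\sigma(C))$, which vanish above the dimension of $L$.
\end{proof}

\begin{thm}\label{thm:berk}
Let $K$ be a complete nontrivially valued non-archimedean field with algebraically closed residue field, such as $\C_p$ or $\C((t))$. Every $n$-admissible complex is a homotopy retract of $X^\an$ for a smooth hypersurface $X\subset\PP^{n+1}_K$. One can take $X$ of any sufficiently large degree.
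\end{thm}

\begin{proof}
The previous section gives $X$, $\sigma$ and $\rho$. The compact space $X^\an$ has dimension at most $n$ by \cite[3.2.6]{berk1}, and it has the homotopy type of a finite complex by \cite[Ch.~14]{hl}. Now apply lemma~\ref{lemma:lift}.
\end{proof}

\begin{thm}\label{thm:sing}
Let $n\ge2$ and let $C$ be a finite complex.
\begin{enumerate}
\item[(a)] $C$ is a homotopy retract of the dual complex of an isolated hypersurface singularity in $\C^{n+2}$ if and only if it is $n$-admissible.
\item[(b)] If $C$ is $n$-admissible, then it is a homotopy retract of the boundary complex of a smooth irreducible hypersurface in $\C^{n+2}$.
\end{enumerate}
\end{thm}

\begin{proof}
The dual complex of an isolated hypersurface singularity of dimension $n+1\ge3$ has dimension at most $n$, and it is simply connected by \cite[3.1]{step}. For a resolution of an isolated normal Cohen--Macaulay singularity of dimension $n+1$, the weight zero part of $H^i$ of the exceptional divisor vanishes for $0<i<n$ by \cite[\S 3]{abw}. This part is the cohomology of the dual complex, so the condition in (a) is necessary.

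Suppose that $C$ is $n$-admissible. Take $K=\C((t))$ with $|t|=e^{-1}$, and let $F$ and $\eta$ be as in proposition~\ref{prop:hyp}. Choose $F_0\in\C[t,t^{-1}][x]$ with $|F_0-F|\le\eta$ on $\B$.

For a hypersurface $X\subset\C^{n+2}$ with coordinates $u_0,\dots,u_{n+1}$, let $L_R(X)$ be the compact space of multiplicative seminorms on $\C[X]$ that are trivial on $\C$ and satisfy $\max|u_i|=R$. By Thuillier \cite[\S\S 3--4]{thuillier}, $L_{1/e}(X)$ is homotopy equivalent to the dual complex at the origin, provided that $X$ passes through the origin and is smooth elsewhere. Likewise $L_e(X)$ is homotopy equivalent to the boundary complex when $X$ is smooth. Each of these spaces is the union of the closed sets $\{|u_i|=R\}$, which are affinoids of dimension at most $n$ over Laurent series fields. So both have covering dimension at most $n$.

For (a), set $u_0=t$ and $u_i=t^2x_i$. Choose $a$ so large that $t^aF_0$ is a polynomial in the $u_i$ vanishing to order at least two at the origin. Let
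$$\Phi=t^aF_0+\Psi,\qquad X=\{\Phi=0\},$$
where $\Psi$ is a general form of degree $D$ in the $u_i$. By Bertini's theorem, $X$ is smooth away from the origin. We have $|\Psi|\le|t|^D$ on $\B$, so $F'=t^{-a}\Phi$ satisfies $|F'-F|\le\eta$ on $\B$ when $D$ is large.

Cover $L_{1/e}(X)$ by the two closed sets
$$\{\max_{i>0}|u_i|\le|u_0|^2\}\quad\text{and}\quad\{\max_{i>0}|u_i|\ge|u_0|^2\}.$$
On the first set $|t|=e^{-1}$, and this set is exactly $\{F'=0\}^\an\cap\B$. It meets the second set where $\|x\|=1$. So $\sigma$ maps $C$ injectively into $L_{1/e}(X)$, and $\rho$ extends by a constant over the second set. Lemma~\ref{lemma:lift} finishes the proof of (a).

For (b), set $u_0=t^{-1}$ and $u_i=x_i$. Let $\Phi=u_0^aF_0+\ell$, where $a$ is large and $\ell$ is a general polynomial of degree one in the $u_i$. Then $X=\{\Phi=0\}$ is smooth and irreducible by Bertini's theorem, and $F'=t^a\Phi$ satisfies $|F'-F|\le\eta$ on $\B$. The subset $\{\max_{i>0}|u_i|\le1\}$ of $L_e(X)$ is $\{F'=0\}^\an\cap\B$, and we conclude as before.
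\end{proof}

\begin{cor}
Let $n\ge3$, and let $A_2,\dots,A_{n-1}$ be finite abelian groups. There is an isolated hypersurface singularity of dimension $n+1$ whose dual complex has $A_i$ as a direct summand of its $i$th integral homology group, for every $i$. The same is true of $X^\an$ for some smooth hypersurface $X\subset\PP^{n+1}_K$, with $K$ as in theorem~\ref{thm:berk}.
\end{cor}

\begin{proof}
The bouquet of the Moore spaces $M(A_i,i)$ is $n$-admissible.
\end{proof}

\begin{rmk}
The range of degrees is sharp, since $H_1$ of an $n$-admissible complex is zero and $H_n$ is free. For $n=2$, every admissible complex is homotopy equivalent to a bouquet of spheres. So four is the smallest dimension in which the bouquet theorem fails for isolated hypersurface singularities.
\end{rmk}

We finish with an arithmetic application. Let $A_0(X)$ be the group of zero-cycles of degree zero on $X$, modulo rational equivalence. Over the real numbers one gets invariants of zero-cycles by counting points modulo $2$ on each connected component \cite{ci}. In the non-archimedean case, the open and closed subsets of $X^q$ can play the role of these components.

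\begin{lemma}\label{lemma:count}
Let $X$ be proper over $K$, let $q$ be separable and irreducible of degree $m$, and let $\chi:X^q\to\Z$ be locally constant. Send a closed point $x$ to $\chi(x)\deg x$ if $x\in X^q$, and to $0$ otherwise. This defines a homomorphism $\chi_*:CH_0(X)\to\Z/m$.
\end{lemma}

\begin{proof}
A closed point outside $X^q$ has degree divisible by $m$. It follows that $\chi_*$ is compatible with pushforward of cycles. So we may assume that $X$ is a normal curve with a finite map $h:X\to\PP^1$, and we must show that $\chi_*(h^*0)=\chi_*(h^*\infty)$.

For $0\le s\le\infty$, let $\zeta_s\in(\PP^1)^\an$ be the Gauss point of radius $s$. These points form a path from $0$ to $\infty$, and $q$ remains irreducible over each $\HH(\zeta_s)$. For $\xi$ over $\zeta_s$, let $d_\xi$ be the local degree of $h$ at $\xi$. It is a multiple of $[\HH(\xi):\HH(\zeta_s)]$, and hence of $m$ when $\xi\notin X^q$. Put
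$$\nu(s)=\sum_{\xi\in X^q,\ h(\xi)=\zeta_s}\chi(\xi)\,d_\xi\ \in\Z/m .$$

Over a small connected neighbourhood of $\zeta_s$, the space $X^\an$ is a disjoint union of pieces $U_\xi$, one for each $\xi$ over $\zeta_s$, where $U_\xi$ is finite and flat of degree $d_\xi$. We can arrange that $U_\xi\cap X^q$ is empty if $\xi\notin X^q$, and that $\chi$ is constant on it otherwise. In the second case the contribution of $U_\xi$ to $\nu(s')$ is $\chi(\xi)d_\xi$ modulo $m$ for all $s'$ near $s$. In the first case it is zero. Thus $\nu$ is locally constant, and $\nu(0)=\nu(\infty)$.
\end{proof}

\begin{thm}\label{thm:cycles}
Let $K$ be a complete nontrivially valued non-archimedean field which has a separable extension of degree $m\ge2$. For all $n\ge2$ and $s\ge1$, there is a smooth hypersurface $X\subset\PP^{n+1}_K$ with a surjection $A_0(X)\to(\Z/m)^s$.
\end{thm}

\begin{proof}
Let $q$ be a separable irreducible polynomial of degree $m$. Let $C=\{0,\dots,s\}$, and let $r$ be its inclusion in $P=C\sqcup\{*\}$. Choose distinct $a_0,\dots,a_s\in K$, and let $V=\{\prod_i(z_1-a_i)=0\}$, which is a disjoint union of copies of $\A^n$.

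Apply lemma~\ref{lemma:split} with $p=q$ and $g_j=y_j$. The set $W$ consists of one unit polydisc in each copy, and $B$ is disjoint from $Z^q$. Define $\rho:Z^q\to P$ to be $i$ over the $i$th polydisc and $*$ elsewhere. This map is locally constant. The section of $\pi$ gives a regular $K$-point over the centre of each polydisc, so $Z$ is adapted.

Proposition~\ref{prop:hyp} now yields a smooth projective hypersurface $X$, points $x_0,\dots,x_s\in X(K)$, and a locally constant map $\rho:X^q\to P$ with $\rho(x_i)=i$. Apply lemma~\ref{lemma:count} to the characteristic functions of the sets $\rho^{-1}(i)$ for $1\le i\le s$. The resulting homomorphism sends the cycles $x_i-x_0$ to the standard basis of $(\Z/m)^s$.
\end{proof}

\begin{cor}
Let $K$ be a $p$-adic field, $n\ge3$ and $m\ge 2$. There are smooth hypersurfaces $X\subset\PP^{n+1}_K$ for which the kernel of the cycle class map
$$CH_0(X)/m\to H^{2n}_{\text{\rm \'et}}(X,\Z/m(n))$$
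is arbitrarily large.
\end{cor}

\begin{proof}
The field $K$ has cohomological dimension two and $2n>n+2$. So the weak Lefschetz theorem shows that the Gysin map from $H^{2n}_{\text{\'et}}(X,\Z/m(n))$ to the cohomology of $\PP^{n+1}_K$ is injective. Since $A_0(\PP^{n+1}_K)=0$, the cycle class map kills $A_0(X)$. The homomorphism of theorem~\ref{thm:cycles} is defined on $CH_0(X)/m$, so the kernel surjects onto $(\Z/m)^s$.
\end{proof}

\begin{rmk}
Other varieties over local fields with a noninjective cycle class map are known \cite{ps,ew}. Esnault and Wittenberg \cite{ew} record the question whether $A_0(X)$ vanishes for every smooth cubic hypersurface of dimension at least three over a $p$-adic field. The hypersurfaces above have large degree, so they do not answer this question. They do show that a positive answer cannot be an instance of a Lefschetz theorem valid in all degrees.
\end{rmk}

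\begin{thebibliography}{ABW}

\bibitem[ABW]{abw} D. Arapura, P. Bakhtary, J. W{\l}odarczyk, {\em The combinatorial part of the cohomology of a singular variety}, arXiv preprint (2009)

\bibitem[Be1]{berk1} V. Berkovich, {\em Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc. (1990)

\bibitem[Be2]{berk2} V. Berkovich, {\em Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. 137 (1999)

\bibitem[Bh]{bhatt} B. Bhatt, {\em Annihilating the cohomology of group schemes}, Algebra Number Theory 6 (2012)

\bibitem[CI]{ci} J.-L. Colliot-Th\'el\`ene, F. Ischebeck, {\em L'\'equivalence rationnelle sur les cycles de dimension z\'ero des vari\'et\'es alg\'ebriques r\'eelles}, C. R. Acad. Sci. Paris 292 (1981)

\bibitem[DT]{dt} A. Dold, R. Thom, {\em Quasifaserungen und unendliche symmetrische Produkte}, Ann. of Math. 67 (1958)

\bibitem[EW]{ew} H. Esnault, O. Wittenberg, {\em On the cycle class map for zero-cycles over local fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016)

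\bibitem[HL]{hl} E. Hrushovski, F. Loeser, {\em Non-archimedean tame topology and stably dominated types}, Ann. of Math. Studies 192 (2016)

\bibitem[J]{jou} J.-P. Jouanolou, {\em Th\'eor\`emes de Bertini et applications}, Birkh\"auser (1983)

\bibitem[K]{kollar} J. Koll\'ar, {\em Simple normal crossing varieties with prescribed dual complex}, Algebr. Geom. 1 (2014)

\bibitem[Mi]{milnor} J. Milnor, {\em Singular points of complex hypersurfaces}, Ann. of Math. Studies 61 (1968)

\bibitem[Mo]{mori} S. Mori, {\em On a generalization of complete intersections}, J. Math. Kyoto Univ. 15 (1975)

\bibitem[PS]{ps} R. Parimala, V. Suresh, {\em Zero-cycles on quadric fibrations: finiteness theorems and the cycle map}, Invent. Math. 122 (1995)

\bibitem[P1]{payne1} S. Payne, {\em Boundary complexes and weight filtrations}, Michigan Math. J. 62 (2013)

\bibitem[P2]{payne2} S. Payne, {\em Topology of nonarchimedean analytic spaces and relations to complex algebraic geometry}, Bull. Amer. Math. Soc. 52 (2015)

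\bibitem[Se1]{serre1} J.-P. Serre, {\em Galois cohomology}, Springer (1997)

\bibitem[Se2]{serre2} J.-P. Serre, {\em Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'{\i}a algebraica, Mexico City (1958)

\bibitem[Sh]{shen} T. Shen, {\em A Lefschetz hyperplane theorem for non-Archimedean Jacobians}, arXiv:1610.02417

\bibitem[St]{step} D. Stepanov, {\em A note on resolution of rational and hypersurface singularities}, Proc. Amer. Math. Soc. 136 (2008); erratum, ibid. 138 (2010)

\bibitem[T]{thuillier} A. Thuillier, {\em G\'eom\'etrie toro\"{\i}dale et g\'eom\'etrie analytique non archim\'edienne. Application au type d'homotopie de certains sch\'emas formels}, Manuscripta Math. 123 (2007)

\end{thebibliography}

\end{document}
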